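\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb}
\newenvironment{proof}{\noindent {\it Proof.~~}\ }{\ \rule{1mm}{2mm}\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\def\dist{\mathop{\rm dist}}

\begin{document}
\title{On Seymour's conjecture for iterated images}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma=(V,E)$ be a finite reflexive relation and let $j$ be a positive integer such that $\Gamma^j(x)\cap\Gamma^-(x)=\{x\}$ for all $x\in V$. Seymour conjectured that some $v\in V$ satisfies
$$|\Gamma^j(v)|\ge 1+j(|\Gamma(v)|-1).$$
Hamidoune proved this for point-symmetric relations. We prove it for all finite relations, once $j$ exceeds an absolute constant. Moreover $v$ may be chosen with almost minimum degree.
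\end{abstract}

\section{Introduction}

Results of Shepherdson \cite{sheph} and Kemperman \cite{Kemp} show that the product sets of a finite subset of a group grow at least linearly, as long as no nontrivial product equals the identity. Several conjectures ask whether the group can be replaced by a digraph.

Consider a digraph with $n$ vertices, minimum outdegree $r\ge1$ and girth $g$. The inequality $n\ge r(g-1)+1$ was conjectured by Behzad, Chartrand and Wall \cite{Behzad} for regular digraphs, and by Caccetta and H\"aggkvist \cite{CH} in general. It was proved by Hamidoune \cite{HEJC} for vertex-symmetric digraphs and by Shen \cite{Shen1} for $n\ge 2r^2-3r+1$. Chv\'atal and Szemer\'edi \cite{CS} obtained $g\le n/r+2500$, and Shen \cite{Shen} lowered the constant to $73$. Related questions are collected in \cite{Sul}.

Seymour predicted that linear growth can always be observed from a single vertex. The conjecture is recorded in \cite{Ham}.

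\begin{conj}\label{conj}
Let $\Gamma=(V,E)$ be a finite reflexive relation and let $j\ge1$. If $\Gamma^j(x)\cap\Gamma^-(x)=\{x\}$ for all $x\in V$, then $|\Gamma^j(v)|\ge1+j(|\Gamma(v)|-1)$ for some $v\in V$.
\end{conj}

The powers of a directed cycle show that the bound is best possible. Hamidoune \cite{Ham} proved the conjecture for point-symmetric relations, using atoms. The case $j=2$ follows from the second neighborhood conjecture, recently proved by OpenAI \cite{OAI}; a shorter proof is given in \cite{BCCT}.

We prove the following:

\medskip
{\it There is an absolute constant $k_0$ such that Conjecture \ref{conj} holds for every finite reflexive relation and every $j\ge k_0$.}
\medskip

No assumption is made on the degrees or on $|V|$. We do not estimate $k_0$, and the method does not reach small values of $j$.

As in the theory of atoms, we start from a set with a smallest boundary, taken in a suitable class. Induction inside this set gives a vertex $u$, and it remains to find $j$ disjoint boundaries in $\Gamma^j(u)$. Since no automorphism is available to move our set forward, we first determine the images of $u$ up to a small error. This shows that the successive boundaries stay in the class and do not return to their starting point. Minimality then gives the exact count. Passing from vertices to sets in a minimal counterexample is also the first step in \cite{Sea,OAI,BCCT}. The only result we assume is Shen's bound.

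\section{Terminology}

All relations are finite, nonempty and reflexive. The elements of $\Gamma(x)\setminus\{x\}$ are the {\em successors} of $x$, and their number is the {\em outdegree} $d(x)$. The minimum outdegree is $\delta(\Gamma)$, the reverse relation is $\Gamma^-$, and the restriction to a set $I$ is $\Gamma[I]$. For real $t\ge0$ we write $\Gamma^t$ for $\Gamma^{\lfloor t\rfloor}$. We say that $x$ {\em reaches $y$ in $t$ steps} if $y\in\Gamma^t(x)$. The least $t$ such that $\Gamma^t(x)$ meets $Y$ is $\dist(x,Y)$. Phrases such as ``has $e$ successors in $A$'' mean ``at least $e$''.

Loops are not counted as cycles. Thus the hypothesis of Conjecture \ref{conj} says that the girth is at least $j+2$.

\begin{theorem}[Shen \cite{Shen}]\label{shen}
A digraph with $n$ vertices and minimum outdegree at least $e\ge1$ has a cycle of length at most $n/e+73$.
\end{theorem}

We often use three facts about a relation of girth greater than $k$.

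\begin{itemize}
\item[(A)] Every nonempty set $C$ contains a vertex with at most $|C|/(k-73)$ successors in $C$. This follows from Theorem \ref{shen}.
\item[(B)] Let $Y\subset L$ and $\mu\ge1$. If each vertex of $Y$ reaches all but $\mu$ vertices of $L$ in $k/2$ steps, then $|Y|\le3\mu$. Indeed two distinct vertices cannot reach each other in $k/2$ steps.
\item[(C)] For sets $L,F$ put $Y_l=\{y\in L:\dist(y,F)\le l\}$. If $l\ge1$, then no vertex of $L\setminus Y_l$ has a successor in $F\cup Y_{l-1}$. Among any $s$ positive integers $l\le l_0$, one has $|Y_l\setminus Y_{l-1}|\le|Y_{l_0}|/s$.
\end{itemize}

Throughout, $k$ is sufficiently large and $r$ is sufficiently large in terms of $k$. We therefore omit the rounding of multiples of $r$ in estimates. Implied constants are absolute, and $o(\cdot)$ refers to $k\to\infty$. Put
$$\sigma=k^{0.7},\quad H=\lceil k^{0.9}\rceil,\quad a=k^{-1/3}r,\quad m=k^{-0.06}r,\quad M=k^{-0.04}r,\quad N=k^{-0.02}r.$$
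Note that $Hr/k$ and $ak/H$ are $o(m)$.

\section{Approximate growth}

In this section $\Gamma$ has girth greater than $k$. In the first lemma we close up an image into a digraph and apply Shen's bound. A similar device is used in \cite{HLLX}.

\begin{lemma}\label{hub}
Let $j\le k$, $q\ge1$, $e>0$, $x\in V$ and $A,S\subset V$. Suppose that each vertex of $(A\cup S\cup\{x\})\cap\Gamma^{j-1}(x)$ either has $e$ successors in $A$, or reaches in $q$ steps a vertex of $S$ other than itself. Then
$$|A\cap\Gamma^j(x)|\ge e(j-q|S|-73).$$
\end{lemma}

\begin{proof}
We may assume that $e$ is an integer and that $j>q|S|+73$. Call $v$ {\em terminal} if $v\notin\Gamma^{j-1}(x)$ or $v$ has $e$ successors in $A$. For each nonterminal $v\in A\cup S\cup\{x\}$ fix $f(v)\in S\cap\Gamma^q(v)\setminus\{v\}$. Since $q|S|<k$, the sequence $v,f(v),f^2(v),\dots$ ends at a terminal vertex $v^*$. Clearly $x^*\in\Gamma^{j-1}(x)$.

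Form a digraph on $A'=A\cap\Gamma^j(x)$ and new sets $\Pi_0,\dots,\Pi_{k-j}$ of size $e$. Join each $\Pi_i$ completely to $\Pi_{i+1}$. Join $v\in A'$ to the successors of $v^*$ in $A$ if $v^*\in\Gamma^{j-1}(x)$, and to $\Pi_0$ otherwise. Treat the vertices of $\Pi_{k-j}$ as copies of $x$ in this rule. All outdegrees are at least $e$.

A shortest cycle $C$ has no two vertices with the same successors. So it meets each $\Pi_i$ at most once, and the sequences $f(v),f^2(v),\dots$ of its vertices are disjoint. If $C$ avoids the new sets, it yields a closed walk of $\Gamma$ of length at most $|C|+q|S|$. Otherwise it yields a walk of length at most $|C|-(k-j+1)+q|S|$ from $x$ to a vertex outside $\Gamma^{j-1}(x)$. In both cases $|C|\ge k+1-q|S|$. Theorem \ref{shen} gives $|A'|+(k-j+1)e\ge e(k+1-q|S|-73)$.
\end{proof}

\begin{lemma}\label{mixed}
Let $j\le k$. Suppose that all vertices of $\Gamma^j(x)$ have outdegree at least $a$, and that all but $10r$ of them have outdegree at least $r$. Then $|\Gamma^j(x)|>(j-\sigma)r$.
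\end{lemma}

\begin{proof}
Put $U=\Gamma^j(x)$. We may assume $|U|\le kr$. Let $Z$ be the set of vertices of $U$ with outdegree less than $r$. Put each vertex of $Z$ in $S$ independently with probability $20(\log k)/a$. Call $v\in U$ {\em unlucky} if it has $a/2$ successors in $Z$ and none in $S$. This event has probability at most $k^{-10}$ and is independent of the event $v\in S$. Hence for some choice we have $|S|\le k^{0.4}$, fewer than $a/2$ vertices are unlucky, and none of them is in $S\cup\{x\}$.

Let $A$ be the set of lucky vertices of $U\setminus Z$. Consider a lucky $v\in\Gamma^{j-1}(x)$ with no successor in $S$. It has a successor in $A$, and it has $r-a$ of them if $v\in A$. For each such $v\in S\cup\{x\}$, add one successor in $A$ to $S$. Lemma \ref{hub} with $q=1$ gives $|U|\ge(r-a)(j-3k^{0.4})>(j-\sigma)r$.
\end{proof}

\begin{corollary}\label{cross}
Let $R,L$ be disjoint, let $x\in R$ and let $j=\lceil|R|/r+\sigma\rceil\le k$. Suppose that each vertex of $R\cap\Gamma^j(x)$ has $r$ successors in $R\cup L$ or $a$ successors in $R$, and that all but $10r$ of these vertices have $r$ successors in $R$. Then $x$ reaches $r-a$ vertices of $L$ in $j+1$ steps.
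\end{corollary}

\begin{proof}
Otherwise Lemma \ref{mixed} applies to $\Gamma[R]$ and gives $|R|>(j-\sigma)r$.
\end{proof}

\section{Connectivity}

In this section $\Gamma$ has girth at least $k+2$, we have $\delta(\Gamma)=r$, and some vertex $v_0$ satisfies $|\Gamma^k(v_0)|\le kr$.

A {\em wave} is a sequence of disjoint sets $L_0,\dots,L_n$ such that, with $R_t=L_0\cup\dots\cup L_t$, we have $\Gamma(L_t)\subset R_{t+1}$ for $1\le t<n$. It is {\em generated} by $L_0,L_1$ if $L_{t+1}=\Gamma(L_t)\setminus R_t$ for these $t$. It is {\em short}, with {\em delay} $\tau\le k/15$, if
$$|L_1|\ge r/2,\qquad |L_1|+\dots+|L_n|\le kr/50,$$
and each vertex of $L_0$ reaches all but $N$ vertices of $L_1$ in $\tau$ steps.

\begin{lemma}\label{short}
The following hold in a short wave.
\begin{itemize}
\item[(i)] If $2\le t\le n$ and $|L_{t-1}|\le5r$, then each vertex of $R_{t-1}$ reaches $r-a$ vertices of $L_t$ in $\tau+k/22$ steps.
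\item[(ii)] Let $1\le t<n$ and $|L_t|\le1.01r$. If $t>1$, assume $|L_{t-1}|\le5r$. Then for some $l\in[k/10,k/5]$ the set $P_t=\{y\in L_t:\dist(y,R_{t-1})>l\}$ is nonempty, and
\begin{equation}\label{step}
\mbox{each nonempty $C\subset P_t$ has a vertex with $r-2r/k$ successors in $(P_t\setminus C)\cup L_{t+1}$.}
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) Apply Corollary \ref{cross} with $R=R_{t-1}\setminus L_0$. In $k/50+\sigma+2$ steps, each vertex of $R$ reaches either $L_0$ or $r-a$ vertices of $L_t$. By (B), at most $3N$ vertices of $L_1$ reach $L_0$ in $k/5$ steps. So each vertex of $L_0$ reaches in $\tau$ steps a vertex of $L_1$ for which the second alternative holds.

(ii) By (B) and (i), or by the definition when $t=1$, at most $0.04r$ vertices of $L_t$ reach $R_{t-1}$ in $k/5$ steps. By (C) we can choose $l$ so that each vertex of $P_t$ has at most $r/(2k)$ successors outside $P_t\cup L_{t+1}$. Now apply (A) to $C$.
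\end{proof}

For a number $\kappa=r+O(r/k)$, put $\xi_0=0$ and $\xi_t=\max(0,|L_t|-\kappa)$ for $t\ge1$. In a short wave,
\begin{equation}\label{deficit}
\kappa-|L_{t+1}|\le O(r/k)+(\xi_{t-1}+\xi_t)/3\qquad(1\le t<n).
\end{equation}
Indeed this follows from (\ref{step}) when (ii) applies, and from (i) when $1.01r<|L_t|\le5r$. In the remaining cases the right side exceeds $\kappa$.

We now define the objects which replace fragments. Let $L,T,O$ be disjoint sets with
$$\Gamma(L)\subset L\cup T\cup O,\qquad r/2\le|L|\le r+M,\qquad |T|\le r+M.$$
A vertex {\em returns} if it reaches all but $N$ vertices of $L$ in $k/20$ steps. The triple $(L,T,O)$ is a {\em front} if:
\begin{itemize}
\item[(F1)] every vertex of $O$ returns;
\item[(F2)] every vertex of $O$ has $r/2$ successors in $L$, or $r/10$ returning successors outside $L$;
\item[(F3)] in the wave generated by $L_0=L\cup O$ and $L_1=T$, the number $|L_1|+\dots+|L_H|-Hr$ is at most $M$.
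\end{itemize}
The number in (F3) is the {\em excess} of the front. The {\em core} of the front is the set $G$ of vertices of $L$ having $r-m$ successors in $T$.

The wave $O,L,T$ is short, so $|T|\ge r-2r/k$. By (B), a returning vertex reaches in $k/20$ steps some $y\in L$ with $\dist(y,O)>k/5$. Corollary \ref{cross} with $R=L$ now shows that
\begin{equation}\label{ret}
\mbox{a vertex which returns, or lies in $L$, reaches $r-a$ vertices of $T$ in $k/15$ steps.}
\end{equation}
In particular the wave in (F3) is short.

Call a short wave {\em proper} if it has delay $2$ and each vertex of $L_0$ has $r/2$ successors in $L_1$ or $r/10$ successors in $L_0$. Put $w_t=\xi_{t-1}+\dots+\xi_{t+H}$. Lemma \ref{short}(i) and the definitions give the following.

\begin{lemma}\label{newfront}
In a proper wave, let $1\le t\le n-H$ and $w_t\le M/2$. Then $(L_t,L_{t+1},R_{t-1})$ is a front, with excess at most $w_t+O(Hr/k)$.
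\end{lemma}

\begin{lemma}
There is a front with $|T|\le r+O(r/k)$.
\end{lemma}

\begin{proof}
Add to $\Gamma^k(v_0)$ a set $\Pi$ of $r$ new vertices with the same successors as $v_0$. Replace the successors of each vertex at distance exactly $k$ from $v_0$ by $\Pi$. The resulting relation $\Phi$ has girth greater than $k$, outdegrees at least $r$, and at most $(k+1)r$ vertices. Lemma \ref{hub} with $S=\emptyset$ gives $|\Phi^j(x)|\ge(j-73)r$ for all $x$ and all $j\le k$.

Put $n=\lfloor k/60\rfloor$. No vertex of $\Phi^{k-n}(y)\setminus\{y\}$ reaches $y$ in $n$ steps, so at most $(n+75)r$ vertices do. Hence $|\Phi^n(x)|\le(n+75)r$ on average, and $|\Phi^n(x)|\le(n+O(1))r$ for at least half of the vertices. Since at most $(n+76)r$ vertices reach $\Pi$ in $n$ steps, we obtain $x\in V$ with $|\Gamma^n(x)|\le(n+O(1))r$.

The wave generated by $\emptyset$ and $\Gamma(x)\setminus\{x\}$ is proper. Summing (\ref{deficit}) with $\kappa=r$ gives $\sum\xi_t=O(r)$. By averaging, some $t\le n-H$ has $\xi_{t+1}=O(r/k)$ and $w_t=O(Hr/k)$. Apply Lemma \ref{newfront}.
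\end{proof}

From now on, {\em $\kappa$ is the minimum of $|T|$ over all fronts}. Thus $\kappa=r+O(r/k)$.

\begin{lemma}\label{count}
Let $m\le\nu=O(M)$. Suppose that a proper wave satisfies $|L_1|\ge\kappa-O(r/k)$ and $|L_1|+\dots+|L_n|\le n\kappa+\nu$. Then $\sum\xi_t=O(\nu)$. Only $O(H)$ of the sets $L_1,\dots,L_n$ have size less than $\kappa$, and each has size at least $\kappa-O(r/k)$.
\end{lemma}

\begin{proof}
Put $\Xi=\sum\xi_t$. By Lemma \ref{newfront}, $|L_{t+1}|\ge\kappa$ unless $t>n-H$ or $w_t>M/2$. There are $O(H+H\Xi/M)$ such $t$. Summing (\ref{deficit}) over them gives $\Xi\le\nu+o(m)+(2/3+o(1))\Xi$. So $\Xi=O(\nu)$, and Lemma \ref{short}(ii) applies to every $t$.
\end{proof}

We also need a version for waves of length close to $k$. Here and below, ``$\nu$ is small'' means that $\nu/r$ is below a suitable absolute constant.

\begin{lemma}\label{long}
Let $\nu\ge m$ be small and let $n=k-H+2$. Let $K_1,\dots,K_n$ be disjoint sets, put $R_t=K_1\cup\dots\cup K_t$, and suppose that
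\begin{itemize}
\item $\Gamma(K_t)\subset R_{t+1}$ for $2\le t<n$, and each vertex of $K_1$ has $r-\nu$ successors in $R_2$;
\item $|K_1|,|K_2|\in[r-\nu,2r]$ and $|R_n|\le n\kappa+\nu$.
\end{itemize}
Call $y\in K_t$ {\em clean} if $\dist(y,R_{t-2})>\min(k/20,n+1-t)$. Then $\sum_t\big||K_t|-\kappa\big|=O(\nu)$, and all but $O(\nu)$ vertices of $R_n$ are clean.
\end{lemma}

\begin{proof}
Define $\xi_t$ as before and put $\Xi=\sum\xi_t$. By Corollary \ref{cross},
\begin{equation}\label{crude}
\mbox{if $t\ge2$ and $|K_t|\le5r$, then $|K_{t+1}|\ge r-a$.}
\end{equation}
Hence $|R_n\setminus R_t|\ge(n-t-1)(r-a)$, and so $|R_t|\le(t+O(k^{2/3}))r$.

Let $2\le t<n$. Put $\mu=4a+2(\xi_{t-2}+\xi_{t-1}+\xi_t)$, adding $2\nu$ if $t\le3$. Call $t$ {\em flat} if $\mu\le r/100$. Put $\ell=\min(k/20,n-t)+1$, and let $Y$ be the set of $y\in K_t$ with $\dist(y,R_{t-1})\le\ell+H/2$. We claim that $|Y|\le11\mu$ if $t$ is flat.

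First consider those $y\in Y$ which reach some $z\in R_{t-2}$ in $\ell+H/2+2\sigma$ steps; here $t\ge3$. There are $2\mu$ vertices of $K_{t-1}$ with fewer than $3\mu$ successors in $R_{t-1}$. Otherwise we could delete all such vertices from $R_{t-1}$ and contradict Lemma \ref{mixed} with $j=k$. Let $P$ consist of $2\mu$ such vertices. Each of them is joined to all but $4\mu$ vertices of $K_t$. By Corollary \ref{cross}, $z$ reaches all but $\mu$ vertices of $K_{t-1}$ in $t+O(\sigma)$ steps. (When the target is $K_2$, we apply the corollary with $r-\nu$ in place of $r$.) As $\ell+H/2+t+O(\sigma)<k$, none of these vertices is joined to $y$. So $y$ is missed by $\mu$ vertices of $P$, and there are at most $8\mu$ such $y$.

Every other $y\in Y$ reaches, in $\ell+H/2$ steps, some $z\in K_{t-1}$ with $\dist(z,R_{t-2})>2\sigma$. By Corollary \ref{cross} with $R=K_{t-1}$, such a $y$ reaches all but $\mu$ vertices of $K_t$ in $k/2$ steps. By (B) there are at most $3\mu$ of them. The claim follows.

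For flat $t$, apply (C) with $F=R_{t-1}$ and $\ell<l\le\ell+H/2$. Put $L=K_t\setminus Y_l$ and $T=\Gamma(L)\setminus L$. All but $O(\mu/H)$ vertices of $T$ are clean vertices of $K_{t+1}$. By (A), $|T|\ge r-2r/k$.

Suppose moreover that $4\le t\le n-H$ and $\xi_{t-2}+\dots+\xi_{t+H}\le M/100$. Then $l>H$, so $\Gamma^H(L)\setminus L\subset Y\cup K_{t+1}\cup\dots\cup K_{t+H}$. Thus $(L,T,\emptyset)$ is a front, and $|T|\ge\kappa$. The extra conditions fail for $O(H+H\Xi/M)$ values of $t$.

Summed over flat $t$, the amount by which $K_{t+1}$ falls short of $\kappa$ clean vertices is therefore
$$O\Big(\frac{ak+\Xi+\nu}{H}\Big)+O\Big(\frac rk\Big(H+\frac{H\Xi}{M}\Big)\Big)=o(\nu+\Xi).$$
By (\ref{crude}), the sum of $\max(0,\kappa-|K_{t+1}|)$ over the other $t$ is at most $\Xi/2$. As $|R_n|\le n\kappa+\nu$, we get $\Xi=O(\nu)$. Hence every $t$ is flat, and there are at least $n\kappa-O(\nu)$ clean vertices.
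\end{proof}

The next result determines the images of a vertex at a front, up to a small error.

\begin{proposition}\label{flat}
Let $(L,T,O)$ be a front with core $G$. Let $u\in V$, $A\subset T\cap\Gamma(u)$, and let $\nu\ge m$ be small. Suppose that the excess of the front, $|T\setminus A|$ and $|\Gamma^k(u)\setminus G|-k\kappa$ are all at most $\nu$. Then there are disjoint sets $X_t\subset\Gamma^{t-1}(A)\setminus G$, $1\le t\le k$, with the following properties, where $X_{\le t}=X_1\cup\dots\cup X_t$.
\begin{itemize}
\item[(a)] $|X_{\le t}|=t\kappa+O(\nu)$ for all $t$, and $|T\setminus X_1|=O(\nu)$.
\item[(b)] If $t\ge2H$, then all but $O(\nu)$ vertices of $\Gamma^t(u)$ lie in $G\cup X_{\le t}$.
\item[(c)] If $t\ge2H$ and $j\le\min(k/20,k+1-t)$, then $\Gamma^j(X_t)$ is disjoint from $G\cup X_{\le t-2}$.
\item[(d)] Let $z\in\Gamma^{k/2}(u)$. If $z\in L$, then $z$ has $r-O(\nu)$ successors in $G\cup T$. If $z\in O$, then $z$ has $r/2-O(\nu)$ successors in $G$.
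\end{itemize}
\end{proposition}

\begin{proof}
Consider the wave $L_0,\dots,L_H$ of (F3). By (\ref{deficit}), $\sum\xi_t=O(\nu)$. So the sets $P_t$ of Lemma \ref{short} exist for $1\le t<H$. By (B), (\ref{ret}) and Lemma \ref{short}(i), $|L_t\setminus P_t|=O(\nu)$.

\medskip
{\bf Step 1.} {\it A set $W$ which is reached on time.}

If a set $S$ misses $\mu=O(\nu)$ vertices of $L_t$, then (\ref{step}) with $C=S\cap P_t$ shows that $\Gamma(S)$ misses at most $\mu+\xi_{t+1}+O(r/k)$ vertices of $L_{t+1}$. These increments add up to $O(\nu)$. Hence $\Gamma^{t-1}(A)$ misses $O(\nu)$ vertices of $L_t$ for all $t\le H$, and so does $\Gamma^t(z)$ for $z\in G$.

Let $z\in P_i$ with $i\le H/2$, and put $C_s=\Gamma^s(z)\cap P_{i+s}$. While $C_s\ne\emptyset$, (\ref{step}) gives
$$|\Gamma^{s+1}(z)\cap L_{i+s}|+|C_{s+1}|\ge|C_s|+r-O(\nu).$$
Take the first $s$ with $|C_{s+1}|<|C_s|+\nu$. Then $s\le2r/\nu=o(H)$, and $\Gamma^{s+1}(z)$ misses $O(\nu)$ vertices of $L_{i+s}$. Consequently $\Gamma^{H-i}(z)$ misses $O(\nu)$ vertices of $L_{H-1}$.

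Let $\nu_1=O(\nu)$ exceed all the above numbers of missed vertices, as well as $2a+\sum\xi_t$. Let $W$ be the set of vertices of $L_H$ with more than $\nu_1$ predecessors in $L_{H-1}$. Applying (\ref{step}) repeatedly, we find $2\nu_1$ vertices of $P_{H-1}$, each joined to all but $3\nu_1$ vertices of $L_H$. Hence $|L_H\setminus W|\le6\nu_1$. We have $W\subset\Gamma^{H-1}(A)$. Each vertex of $G$ reaches all of $W$ in $H$ steps, and each vertex of $P_i$, $i\le H/2$, does so in $H-i+1$ steps.

\medskip
{\bf Step 2.} {\it The first sets $X_t$.}

Put $X_1=A\cap P_1$. For $1\le t\le H-3$, apply (\ref{step}) to $C=\Gamma^{t-1}(A)\cap P_t$, and let $X_{t+1}$ consist of $r-2r/k$ of the successors it provides. Remove from $X_2$ its $O(\nu)$ vertices outside $P_1\cup P_2$. These sets are disjoint, lie in $L_1\cup\dots\cup L_{H-2}$, and satisfy (a).

Each of their vertices reaches all of $W$ in $H$ steps. Indeed let $z\in X_{t+1}$ with $t\ge2$, so that $\dist(z,R_{t-1})\ge k/10$. If $t+2\le H/2$, then $z$ has a successor in $P_t\cup P_{t+1}\cup P_{t+2}$, and Step 1 applies. Otherwise Corollary \ref{cross}, with $R=L_t\cup\dots\cup L_{H-2}$, shows that $z$ reaches $r-a$ vertices of $L_{H-1}$ in $H/2+O(\sigma)$ steps. Since the girth is at least $k+2$,
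\begin{equation}\label{avoid}
\Gamma^{k+1-H}(W)\cap(G\cup P_1\cup X_{\le H-2})=\emptyset.
\end{equation}

{\bf Step 3.} {\it The remaining sets $X_t$.}

Put $D_{H-1}=\Gamma^{H-2}(A)\cap P_{H-1}$ and $D_H=W$. For $H\le t\le k$ put $D_{t+1}=\Gamma(D_t)\setminus(D_{H-1}\cup\dots\cup D_t)$. Then $D_t\subset\Gamma^{t-1}(A)$. By (\ref{avoid}), all these sets, including $D_{k+1}$, are disjoint from $G\cup X_{\le H-2}$. The hypothesis on $u$ gives
\begin{equation}\label{budget}
|D_{H-1}|+\dots+|D_k|\le(k-H+2)\kappa+O(\nu).
\end{equation}
Apply Lemma \ref{long} to $K_i=D_{i+H-2}$, and let $X_t$ be the set of clean vertices of $D_t$. This proves (a). Together with (\ref{avoid}), it proves (c).

For $H<t\le k$, put $\Lambda_t=D_{t+1}\cap\Gamma^t(u)$. Replace $D_t$ by $D_t\cup\Lambda_t$, and generate the later sets from it, up to the index $k$. The new sets lie in $\Gamma^k(u)$ and in $D_{H-1}\cup\dots\cup D_{k+1}$. So they still satisfy (\ref{budget}), and Lemma \ref{long} gives $|\Lambda_t|=O(\nu)$.

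Let $t\ge2H$. Then $\Gamma^t(u)$ has $O(\nu)$ vertices in $X_{t+1}\cup X_{t+2}$. It has none in $X_s$ for $s\ge t+3$, since all successors of such a vertex would lie in $\Lambda_{s-2}\cup\Lambda_{s-1}\cup\Lambda_s$. By (a), only $O(\nu)$ vertices of $\Gamma^k(u)$ lie outside $G\cup X_{\le k}$. This proves (b).

Finally, no vertex of $X_t$ with $t\le k/2+1$ returns or lies in $L$. For $t<H$ this holds because its distance to $L_0$ is at least $k/10$. For $t\ge H$ it follows from (\ref{ret}) and (\ref{avoid}). Let $z\in\Gamma^{k/2}(u)$. By (b), among the successors of $z$ which return or lie in $L$, all but $O(\nu)$ are in $G$. Now (F1) and (F2) give (d).
\end{proof}

\section{Iterated image size}

The bound on $d(v)$ in the next statement is needed for the induction.

\begin{theorem}\label{main}
There is a constant $k_0$ such that the following holds for all $k\ge k_0$. Let $\Gamma=(V,E)$ be a finite reflexive relation with $\Gamma^k(x)\cap\Gamma^-(x)=\{x\}$ for all $x\in V$. Then some $v\in V$ satisfies
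$$|\Gamma^k(v)|\ge1+k\,d(v)\qquad\mbox{and}\qquad d(v)\le(1+k^{-1/2})\,\delta(\Gamma).$$
\end{theorem}

\begin{proof}
Call two vertices {\em twins} if they have the same successors and the same predecessors. Take a counterexample with the fewest classes of twins, and put $r=\delta(\Gamma)$. Clearly $r\ge1$. Replacing each vertex by $b$ twins preserves the girth and the number of classes, and multiplies $d(v)$ and $|\Gamma^k(v)|-1$ by $b$. So we may assume that $r$ is as large as we wish. We have
\begin{equation}\label{bad}
|\Gamma^k(v)|\le k\,d(v)\quad\mbox{whenever }d(v)\le(1+k^{-1/2})r.
\end{equation}
In particular the previous section applies.

Fix a sufficiently small absolute constant $\gamma>0$. Let $(L,T,O)$ be a front with core $G$. A {\em witness} of this front is a pair $(u,B)$, with $u\in G$ and $B\subset L\cup O$, such that each vertex of $B$ has $\gamma r$ successors in $G\cup T$, and $A=\Gamma(u)\cap T$ satisfies
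\begin{equation}\label{wit}
|A|\ge r-2r/k,\qquad|\Gamma^k(u)\setminus G|\le k|T|+m,\qquad|\Gamma^k(u)\setminus B|<k|A|.
\end{equation}

{\bf Step 1.} {\it Every front with $|T|\le\kappa+N/k$ has a witness.}

Let $F$ consist of the vertices of $L$ with fewer than $\gamma r$ successors in $G\cup T$, and the vertices of $O$ with fewer than $r/4$ successors in $G$. Each vertex of $F$ lies in $O$, or has a successor in $O$, or has $(1-\gamma)r$ successors in $L$. So it reaches all but $2\gamma r$ vertices of $L$ in $k/20+1$ steps. Put $Y_l=\{y\in L:\dist(y,F)\le l\}$. By (B) and (C), there is $l\in[1,k/5]$ with $|Y_l|\le6\gamma r$ and $|Y_l\setminus Y_{l-1}|\le31\gamma r/k$. Put
$$I=(L\setminus Y_l)\cup(O\setminus F),\qquad\Phi=\Gamma[I],\qquad\delta=\delta(\Phi).$$
The successors of $L\cap I$ lie in $I\cup T\cup(Y_l\setminus Y_{l-1})$. Each vertex of $O\cap I$ has $r/5$ successors in $G\cap I$. Hence each vertex of $I\setminus G$ has outdegree at least $m/2$ in $\Phi$, and reaches $m/2$ vertices of $L\cap I$ in two steps of $\Phi$.

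We claim that for every $x\in I$,
\begin{equation}\label{core}
|\Phi^k(x)\cap G|\ge(\delta-rk^{-5})(k-k^{0.1}).
\end{equation}
Put each vertex of $L\cap I$ in $S$ independently with probability $20(\log k)/m$. Call $v\in I$ {\em unlucky} if it has a successor in $I\setminus G$ but reaches no vertex of $S\setminus\{v\}$ in three steps of $\Phi$. This event has probability at most $k^{-10}$ and is independent of the event $v\in S$. So for some choice we have $|S|\le k^{0.07}$, at most $rk^{-5}$ vertices of $G\cap I$ are unlucky, and no vertex of $S\cup\{x\}$ is unlucky. Lemma \ref{hub}, applied in $\Phi$ with $q=3$ to the lucky vertices of $G\cap I$, gives (\ref{core}). In particular $\delta\le1.1r/k$.

By (\ref{ret}), each vertex of $I$ reaches $T$ in $k/15$ steps. The vertices of the set $P_2$ of the wave in (F3) do not, so $I$ misses a whole class of twins. By minimality the theorem holds for $\Phi$. Let $u$ be the vertex it provides, let $d'$ be its outdegree in $\Phi$, and put $B=\Phi^k(u)$. Then
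$$|B|\ge1+kd'\qquad\mbox{and}\qquad d'\le(1+k^{-1/2})\delta\le2r/k.$$
In particular $u\in G$. Write $d(u)=d'+|A|+\lambda$, where $\lambda\le31\gamma r/k$ counts the successors of $u$ in $Y_l$. Since $d(u)\le r+O(r/k)$, (\ref{bad}) applies to $u$. With (\ref{core}) it gives
$$|\Gamma^k(u)\setminus G|\le k|T|+k\lambda+m.$$
Thus Proposition \ref{flat} applies with $\nu=32\gamma r$. As $\gamma$ is small, (d) shows that $\Gamma^{k/2}(u)\cap F=\emptyset$. Hence $\lambda=0$, and (\ref{wit}) follows from (\ref{bad}).

\medskip
{\bf Step 2.} {\it The wave of a witness.}

Define the {\em error} $\nu$ of a front as $2m$ plus the larger of its excess and $k(|T|-\kappa)$. Suppose that $\nu=O(M)$, and let $(u,B)$ be a witness. Then Proposition \ref{flat} applies to $u$, $A$ and $\nu$. The {\em wave of the witness} is the wave of length $n=\lfloor k/60\rfloor$ generated by
$$L_0=G\cup\big((L\cup O)\cap\Gamma^{k/2}(u)\big),\qquad L_1=A.$$
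For $t\ge1$ we have $L_t\subset\Gamma^t(u)\setminus(L\cup O)$. By (a) and (b), $|L_1|+\dots+|L_n|\le n\kappa+O(\nu)$.

Each vertex of $G$ is joined to all but $2m$ vertices of $A$. By (d), each other vertex of $L_0$ has $r-O(\nu)$ successors in $G\cup A$ or $r/4$ successors in $G$. So the wave is proper, and Lemma \ref{count} applies to it.

\medskip
{\bf Step 3.} {\it A chain of $k$ sets.}

Among all fronts with $|T|\le\kappa+m/k$ and all their witnesses, choose one for which $|A|$ is minimum. From now on $L,T,O,G,u,B,A$ refer to this choice, and the $X_t$ are the sets given for it by Proposition \ref{flat}. Note that $|A|\le\kappa$ and that the error is $O(M)$.

We construct sets $C_i\subset\Gamma^i(u)$, $1\le i\le k$, in stages. Put $J=\lfloor k/100\rfloor$. At the start of a stage we have $C_1,\dots,C_p$ and a front with error $\nu$. In the first stage $p=0$, and we use the chosen front and witness. In later stages the first set of the front is $C_p$, and we use any witness. Let $(L_i)$ be the wave of the witness. Choose $t$ as follows.
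\begin{itemize}
\item If $k-p\le1.6J$, take $t=k-p$. This is the last stage.
\item Otherwise, if $\xi_1+\dots+\xi_{J+H}\le m/1000$, take $t\in[J/2,J]$ with $\xi_{t+1}\le m/k$. We call such a stage {\em quiet}.
\item Otherwise take $t\in[J+H,1.5J]$ with $\xi_{t+1}=O(\nu/k)$ and $w_t=O(\nu H/k)$. This is possible because $\sum\xi_i=O(\nu)$.
\end{itemize}
Put $C_{p+i}=L_i$ for $1\le i\le t$. Unless the stage is the last one, $(L_t,L_{t+1},R_{t-1})$ is a front by Lemma \ref{newfront}, and the next stage starts from it. Its error is $O(\nu)$, and it is $O(m)$ after a quiet stage. There are at most $201$ stages, so all errors are $O(M)$ and Step 1 always applies. In every stage $t\ge J/10$.

By Lemma \ref{count}, the amounts by which the $|C_i|$ fall short of $\kappa$ add up to $O(Hr/k)=o(m)$. So if some stage other than the last is not quiet, then $\sum|C_i|>k\kappa$.

Suppose that all these stages are quiet. Then the last wave has $\sum\xi_i=O(m)$. By Lemma \ref{newfront}, every $C_i$ which is not the first set of its stage has size at least $\kappa$. The first set of each stage has size at least $|A|$, by the choice of $A$. In both cases,
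\begin{equation}\label{total}
|C_1|+\dots+|C_k|\ge k|A|.
\end{equation}

{\bf Step 4.} {\it The sets $C_i$ are disjoint and avoid $B$.}

For a given stage put $j=t+1$, except that $j=t$ in the last stage. We show by induction on the stages that $L_1\cup\dots\cup L_j$ is disjoint from $B\cup G\cup C_1\cup\dots\cup C_p$. For the first stage this holds because $B\cup G\subset L\cup O$.

Consider a later stage, with front $(C_p,T',O')$ and witness vertex $u'$. By induction the sets $C_1,\dots,C_p,T'$ are disjoint and avoid $G$. Compare their sizes with (a) and (b) at the times $p-1$, $p$ and $p+1$. We find that $C_p$ differs from $X_p$, and $T'$ from $X_{p+1}$, in $O(M)$ vertices.

So Proposition \ref{flat} applies to this front, to $u'$ and to $A'=\Gamma(u')\cap T'\cap X_{p+1}$, with $\nu=O(M)$. Let $z\in\Gamma^j(u')$. By (b) at time $j+1$, all but $O(M)$ successors of $z$ lie in $C_p\cup\Gamma^j(A')$. Put $\Omega=G\cup X_{\le p-1}$. Since $j\le\min(k/20,k-p)$, property (c) of the original sets $X_i$ shows that $\Gamma^j(A')$ avoids $\Omega$. Also $|C_p\cap\Omega|=O(M)$. Therefore $z$ has only $O(M)$ successors in $\Omega$.

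On the other hand, each vertex of $B\cup G$ has $\gamma r-O(M)$ successors in $G\cup X_1\subset\Omega$. By (b), each vertex of $\Gamma^{p-2}(u)$ has $r-O(M)$ successors in $\Omega$. Hence $\Gamma^j(u')$ avoids $B\cup G\cup C_1\cup\dots\cup C_{p-2}$. The sets $L_1,\dots,L_j$ also avoid $C_p\cup O'$, which contains $C_{p-1}\cup C_p$. This completes the induction.

Now (\ref{total}) gives $|\Gamma^k(u)\setminus B|\ge k|A|$, contrary to (\ref{wit}).
\end{proof}

Theorem \ref{main} proves Conjecture \ref{conj} for all $j\ge k_0$. As observed in \cite{Ham}, the conjecture gives a lower bound on the order of a digraph with given girth.

\begin{corollary}
Let $D$ be a digraph with $n$ vertices and finite girth $g\ge k_0+2$. If all outdegrees are at least $r$ and all indegrees are at least $s$, then
$$n\ge1+(g-2)r+s.$$
\end{corollary}

\begin{proof}
Add all loops to obtain $\Gamma$, and apply Theorem \ref{main} with $k=g-2$. The set $\Gamma^{g-2}(v)$ has at least $1+(g-2)r$ elements and contains no predecessor of $v$.
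\end{proof}

For $s=r$ this is the bound of Behzad, Chartrand and Wall.

\end{document}
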